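# Near-logarithmic hardness of guarding simple polygons and of covering points by lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been open whether the art gallery problem with point guards in simple polygons has a constant-factor approximation algorithm. The same question has been open for covering planar points by lines. We show that neither problem has one unless P = NP. Unless NP ⊆ BPP, neither can be approximated within $(\log N)^{1-\varepsilon}$ for any $\varepsilon>0$. Known algorithms achieve $O(\log N)$ on our instances, so the exponent is optimal.

## 1. Introduction

We study two problems.

- **Point Guard.** Given a simple polygon with $N$ vertices, find the fewest points in it that together see the whole polygon.
- **Point Line Cover.** Given $N$ points in the plane, find the fewest lines that cover them.

### Previous results

Point Guard is NP-hard [LL86] and $\exists\mathbb R$-complete [AAM22]. Eidenbenz, Stamm and Widmayer [ESW01] proved it APX-hard, and obtained logarithmic hardness only for polygons *with holes*. Bonnet and Miltzow [BM17], building on [EH06], gave a randomized $O(\log \mathrm{OPT})$-approximation for simple polygons with integer vertices in general position.

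Point Line Cover is NP-hard [MT82] and APX-hard [KAR00, BHN01, DJ15]. The reduction from Vertex Cover in [KPR16] cannot give a factor beyond 2. The greedy algorithm achieves $O(\log N)$, and [BG95] gives $O(\log\mathrm{OPT})$. Dumitrescu and Jiang [DJ15] highlight this gap.

To my knowledge, no superconstant hardness was known for either problem. Elbassioni, Gajjala and Ray [EGR26] recently excluded constant factors for hitting boxes in $\mathbb R^3$ and halfspaces in $\mathbb R^6$ by points from a prescribed set. Lower bounds on $\varepsilon$-nets for lines [Alo12, BSo18, BSa20] are now tight, by Hoshen and Samotij [HS26]. These give integrality gaps rather than computational hardness.

### New result

**Theorem 1.** The following hold for both Point Guard and Point Line Cover, even if only the optimum value is to be approximated.

- **(a)** Approximation within any constant factor is NP-hard.
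- **(b)** For every $\varepsilon>0$, no randomized polynomial-time algorithm achieves ratio $(\log N)^{1-\varepsilon}$, unless NP ⊆ BPP.
- **(c)** No such algorithm achieves ratio $o(\log N/(\log\log N)^2)$, unless NP ⊆ BPTIME$(n^{O(\log\log n)})$.

The polygons can be taken to satisfy the assumptions of [BM17].

Vertex guards admit an $O(\log\log\mathrm{OPT})$-approximation [KK11]. Part (b) therefore also separates point guards from vertex guards.

### Approach

Our approach resembles an idea of Akitaya, Brüning, Chambers and Driemel [ABCD21] from subtrajectory clustering. They replace a complicated set system by a *proxy* system of bounded VC-dimension that approximately preserves optimal solutions. Their proxies are canonical simplifications computed from local data. These have so few possible behaviours that one random sample handles them all.

Our goal is a lower bound. We replace Label Cover by a proxy system of points and lines, which has VC-dimension 2. The difficulty is that a solution may use arbitrary points of space. To control it, we replace each local piece of the solution by a canonical simplification from a small family, and one random sample handles the whole family (Lemma 3).

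No theorem of [ABCD21] is needed. The small family comes from the container argument of Campos and Samotij [CS24]. Applying containers to random subsets of grids is an idea of Balogh and Solymosi [BSo18].

**Notation.** For a set $\mathcal L$ of lines in real projective space $\mathbb P^d$, let $\tau(\mathcal L)$ be the least number of points meeting all of them. For a finite set $U$, let $U_\rho$ contain each element independently with probability $\rho$. For a family $\mathcal I$ closed under taking subsets, let $\operatorname{dist}(A,\mathcal I)$ be the least number of elements whose deletion puts $A$ in $\mathcal I$.

## 2. Containers

The following lemma is the hard-core argument of [CS24], with the conclusion stated in the form we need.

**Lemma 2.** Let $\mathcal I\subseteq 2^V$ be closed under taking subsets. Let $0<\rho\le\delta<1$ and $\varphi\ge\rho|V|/\delta$. There is a family of at most $\sum_{j\le\varphi}\binom{|V|}{j}$ subsets of $V$, called containers, such that:

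1. every $I\in\mathcal I$ has $|I\setminus U|\le\varphi$ for some container $U$;
2. every container $U$ has $\mathbb E\operatorname{dist}(U_\rho,\mathcal I)\le\delta\rho|V|$.

*Proof.* Order $V$ and put $\lambda=\rho/(1-\rho)$. For disjoint $F\in\mathcal I$ and $U\subseteq V$, let
$$\Xi(F,U)=\sum_{A\subseteq U,\ F\cup A\in\mathcal I}\lambda^{|A|}\ \ge 1 .$$
Let $\mathbf A$ be a random set from this sum, chosen with probability proportional to its term.

Given $I\in\mathcal I$, start with $(F,U)=(\emptyset,V)$. While some $v\in U$ has $\Pr[v\in\mathbf A]<(1-\delta)\rho$, remove the first such $v$ from $U$, and add it to $F$ if $v\in I$. Throughout, $F\subseteq I\subseteq F\cup U$. The final $U$ is the container of $I$. It is determined by the final $F$, because running the procedure on $F$ produces the same steps.

No step increases $\Xi$. Adding $v$ to $F$ multiplies $\Xi$ by $\Pr[v\in\mathbf A]/\lambda<1-\delta$. Initially $\Xi\le(1-\rho)^{-|V|}$. Hence
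$$(1-\delta)^{|F|}\ge(1-\rho)^{|V|}\ge(1-\delta)^{\rho|V|/\delta},$$
so $|F|\le\varphi$. This proves property 1 and the bound on the number of containers.

Consider the final state. Conditioned on $\mathbf A\setminus\{v\}$, the probability that $v\in\mathbf A$ is $0$ or $\rho$. Exposing elements one at a time therefore gives a coupling with $\mathbf A\subseteq U_\rho$. We have $\mathbf A\in\mathcal I$, and the stopping rule gives $\mathbb E|U_\rho\setminus\mathbf A|\le\delta\rho|U|$. ∎

## 3. The gadget

Fix an integer $k\ge1$ and a set $\Lambda$ of $m$ *colours*. Let $Z$ be the least power of two with $Z\ge1000k^2m$, and let $D=Z^{22k}$.

A *frame* is a set $\mathcal G$ of $MD$ distinct lines in a real projective space, where $D\le M\le D^4$, together with disjoint point sets $\Omega_1,\dots,\Omega_k$, called *columns*. We require:

- **(F1)** $|\Omega_i|\le2M$, and each $g\in\mathcal G$ has exactly one point $g[i]$ in $\Omega_i$.
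- **(F2)** Each point of a column lies on at most $D$ lines of $\mathcal G$. Each point of the space lies on at most $kD$.

An *item* is an element of $V=\bigcup_iV_i$, where $V_i=\Omega_i\times\Lambda$. Note that $|V|\le ZM$. A *pattern* is a partial function $\pi$ from $\{1,\dots,k\}$ to $\Lambda$. A line $g$ *realizes $\pi$ in* $I\subseteq V$ if $(g[i],\pi(i))\in I$ for all $i\in\operatorname{dom}\pi$.

Put $p=Z^{-3}$ and $\sigma=pM$. Independently give each column point at most one colour, each colour having probability $p$. The resulting items are the *sites*, and $S$ denotes the set of sites.

**Lemma 3.** With probability at least $0.99$, there are maps $\Delta_i:2^{\Omega_i}\times\mathcal G\to2^\Lambda$ such that the following hold, with $\omega$ uniform in $\mathcal G$.

- **(A)** Each column has at most $4\sigma$ sites of each colour.
- **(B)** For every $Y\subseteq\Omega_i$, we have $\mathbb E_\omega|\Delta_i(Y,\omega)|\le2|Y|/\sigma+2$.
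- **(C)** Let $X$ be any set of at most $Z\sigma$ points of the space. With probability at least $4/5$ over $\omega$, every pattern $\pi$ satisfying
$$\pi(i)\notin\Delta_i(X\cap\Omega_i,\omega)\quad\text{for all }i\in\operatorname{dom}\pi$$
is realized in $S$ by some line of $\mathcal G$ that misses $X$.

For fixed $k,m$ and a rational frame, such an $S$ can be found in deterministic polynomial time.

Informally, $X$ can do no more than buy colours in each column, at a price of about $\sigma$ per colour. The colours bought in a column depend only on the part of $X$ in that column.

*Proof.* For a set $\mathcal B$ of patterns, define $\mathcal I_{\mathcal B}\subseteq 2^V$ as follows. A set $I$ belongs to $\mathcal I_{\mathcal B}$ if there is a *witness* $X$ of at most $Z\sigma=M/Z^2$ points such that

- no point of $X$ carries an item of $I$, and
- $X$ meets every line of $\mathcal G$ that realizes a pattern of $\mathcal B$ in $I$.

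This family is closed under taking subsets. Apply Lemma 2 to it with $\rho=Z^{-11}$, $\delta=Z^{-3}$ and $\varphi=M/Z^7$. The containers do not depend on $S$.

**Step 1. If $U$ is a container for $\mathcal I_{\mathcal B}$, fewer than $MD/10$ lines realize a pattern of $\mathcal B$ in $U$.**

Suppose otherwise. Then for some $0\le j\le k$, at least $MD/(20k)$ lines $g$ realize in $U$ a pattern of $\mathcal B$ with domain of size $j$. For each such $g$, fix a corresponding set $I_g\subseteq U$ of $j$ items. These items lie at distinct points of $g$.

Call $g$ *alive* if $I_g\subseteq U_\rho$. Put $\mu=\rho^jD\ge\sqrt D$. We claim that with probability at least $1/2$:

1. at least $\mu M/(40k)$ lines are alive;
2. each point $z$ lies on at most $6k\mu$ alive lines $g$ for which $I_g$ has no item at $z$;
3. each item lies in $I_g$ for at most $6\mu/\rho$ alive lines $g$.

The number of alive lines has mean $\bar a\ge\mu M/(20k)$. Two sets $I_g$ share at most one item, and each meets at most $kD$ others. The variance is therefore at most $\bar a(1+k\mu/\rho)$. By Chebyshev's inequality, statement 1 fails with probability at most $160k^2/(\rho M)<1/4$.

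Lines through a common point are disjoint elsewhere. So the count in statement 2 is a sum of independent indicators, with mean at most $k\mu$. For an item $v$, the count in statement 3 is at most the number of $g$ with $v\in I_g$ and $I_g\setminus\{v\}\subseteq U_\rho$. This is also a sum of independent indicators, with mean at most $\mu/\rho$.

Such a sum exceeds $t$ with probability at most $2^{-t}$ when $t$ is at least six times its mean. Only points on two or more lines matter in statement 2, so there are at most $2D^{10}$ counts to consider. Since $2D^{10}2^{-6\sqrt D}<1/4$, the claim follows.

Assume statements 1–3, and let $U_\rho\setminus A\in\mathcal I_{\mathcal B}$ with witness $X$. For each alive line $g$, either $I_g$ meets $A$, or $g$ meets $X$ at a point carrying no item of $I_g$. Thus
$$\frac{\mu M}{40k}\le\frac{6\mu}{\rho}|A|+6k\mu\frac M{Z^2},$$
which gives $|A|\ge\rho M/(480k)$. Consequently
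$$\mathbb E\operatorname{dist}(U_\rho,\mathcal I_{\mathcal B})\ge\frac{\rho M}{960k}>\frac{\rho M}{Z^2}\ge\delta\rho|V|,$$
contradicting Lemma 2.

**Step 2. One sample handles all simplifications.**

Let $\mathcal W_i$ consist of the sets $V_i\setminus U$, over all $\mathcal B$ and all containers $U$ for $\mathcal I_{\mathcal B}$. There are at most $2^{(m+1)^k}\le2^\varphi$ choices of $\mathcal B$. Each has at most $(eZ^8)^\varphi$ containers. Hence $|\mathcal W_i|+1\le Z^{10\varphi}$.

A *simplification* is a union of at most $Z^2$ members of one $\mathcal W_i$. The number of simplifications is at most $kZ^{10\varphi Z^2}\le e^{\sigma/Z}$.

Call $S$ *good* if (A) holds and every simplification $W$ satisfies
$$p|W|\le2|S\cap W|+\sigma.\tag{1}$$
The variable $|S\cap W|$ is a sum of independent indicators, one per point, with mean $p|W|$. Inequality (1) is trivial if $p|W|\le\sigma$. Otherwise it fails with probability at most $e^{-\sigma/8}$, by Chernoff's bound. Property (A) fails with probability at most $Ze^{-2\sigma/3}$. Since $\sigma\ge Z^{19}$, the set $S$ is good with probability at least $0.99$. Fix a good $S$.

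**Step 3. The maps $\Delta_i$.**

Given $Y\subseteq\Omega_i$, say that $W\in\mathcal W_i$ is *covered* by $Y$ if at most $\varphi$ sites in $W$ lie at points outside $Y$. Start with $W^*=\emptyset$. While some covered $W$ has $|W\setminus W^*|>M/Z$, add the first such $W$, in a fixed order, to $W^*$.

This takes at most $2mZ\le Z^2$ steps, so the result $W_i^*(Y)$ is a simplification. Define
$$\Delta_i(Y,\omega)=\{c:(\omega[i],c)\in W_i^*(Y)\}.$$
Each point carries at most one site, so $|S\cap W_i^*(Y)|\le|Y|+Z^2\varphi\le|Y|+\sigma/2$. By (F2), $\omega[i]$ takes each value with probability at most $1/M$. Together with (1), this gives
$$\mathbb E_\omega|\Delta_i(Y,\omega)|\le|W_i^*(Y)|/M\le2|Y|/\sigma+2,$$
which is (B).

**Step 4. Proof of (C).**

Given $X$, let $\mathcal B$ be the set of patterns not realized in $S$ by any line that misses $X$. Let $I$ be the set of sites at points outside $X$. Then $I\in\mathcal I_{\mathcal B}$, so some container $U$ for $\mathcal I_{\mathcal B}$ has $|I\setminus U|\le\varphi$.

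Thus $V_i\setminus U$ is covered by $X\cap\Omega_i$. By the stopping rule, at most $M/Z$ items of $V_i$ lie in neither $U$ nor $W_i^*(X\cap\Omega_i)$. Call these items exceptional.

By Step 1, with probability at least $1-1/10-k/Z\ge4/5$, the line $\omega$ realizes no pattern of $\mathcal B$ in $U$ and no $\omega[i]$ carries an exceptional item. Such an $\omega$ realizes in $U$ every pattern $\pi$ as in (C). Hence $\pi\notin\mathcal B$, as required.

**Derandomization.** For fixed $k,m$, the frame has bounded size. A witness may be restricted to column points, intersection points of two lines, and one further point per line. So all simplifications can be enumerated, and a good $S$ can be found by exhaustive search. ∎

## 4. From Label Cover to lines in $\mathbb P^5$

A Label Cover instance is a bipartite multigraph with an alphabet $\Sigma$ and a relation $R_e\subseteq\Sigma^2$ on each edge $e$. Its *value* is the largest fraction of edges satisfied by a labelling of the vertices.

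**Proposition 4.** Suppose we are given an instance with $n$ edges and $|\Sigma|\le2^s$, where $s\ge1$ is an integer, and a power of two $r\ge16$. In randomized time $n^{O(1)}(rs)^{O(rs)}$ we can construct a set $\mathcal L$ of rational lines in $\mathbb P^5$ and a number $B$ such that, with probability at least $0.99$:

- if the value is $1$, then $\tau(\mathcal L)\le B$;
- if the value is less than $1/(160r^2)$, then $\tau(\mathcal L)>rB/2^{15}$.

For fixed $r,s$, the construction can be done in deterministic polynomial time.

### 4.1 Uniform marginals

Replace each vertex by one copy for each incident edge. Each side now has $n$ vertices, which we name $0,\dots,n-1$. A random *constraint* $(u,v,R)$ is obtained by choosing a uniform original edge, taking its relation, and choosing independent uniform copies of its endpoints. Both $u$ and $v$ are then uniform.

The value is unchanged. An old labelling lifts to the copies. A new labelling gives an old one of the same expected value, by choosing a random copy of each vertex.

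### 4.2 Colours

We encode labels by sets of colours, in the spirit of the set cover reduction of [LY94] and the use of dispersers in [Uma99].

Let $\mathbb F$ be a field of characteristic two with $rs\le|\mathbb F|<2rs$. Let $\psi:\mathbb F\to\mathbb F_2^{\log_2r}$ be an $\mathbb F_2$-linear surjection. Identify the labels with distinct polynomials over $\mathbb F_2$ of degree less than $s$. Put
$$\Lambda=\mathbb F^2\times\mathbb F_2^{\log_2r},\qquad\Lambda_a=\{(x,y,\psi(y\,a(x))):x,y\in\mathbb F\}.$$
Then $2^{12}\le m=|\Lambda|\le4r^3s^2$ and $|\Lambda_a|=m/r$. Distinct labels agree on at most a $1/r$ fraction of the $x$, so $|\Lambda_a\cap\Lambda_b|\le2m/r^2$ for $a\neq b$.

For $\Delta\subseteq\Lambda$, let $\operatorname{List}(\Delta)=\{a:|\Lambda_a\cap\Delta|\ge m/(2r)\}$. We have the Johnson-type bound
$$|\Delta|\le m/16\ \Longrightarrow\ |\operatorname{List}(\Delta)|\le r/2.\tag{2}$$
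To see this, suppose the list has $\ell$ labels, and let $d_c$ count those with $c\in\Lambda_a$. By Cauchy–Schwarz,
$$\Big(\frac{\ell m}{2r}\Big)^2\le|\Delta|\sum_cd_c^2\le\frac m{16}\Big(\frac{\ell m}r+\frac{2\ell^2m}{r^2}\Big),$$
which gives $\ell\le r/2$.

### 4.3 Geometry

Put $w=8rs$ and $k=2w$, and take $Z,D$ as in Section 3. Choose a prime $P$ with $n\le P\le2n$. Define
$$\Gamma_h=\{0,\dots,wh-1\}\times\{0,\dots,h-1\},\qquad K=w\max(P,D),\qquad q=K^2,\qquad T=\begin{pmatrix}1&q\\q^2&q^4\end{pmatrix}.$$
The matrix $T$ is invertible.

Call a nonzero $\theta\in\mathbb R^2$ *small* if it is a multiple of an integer vector whose entries have absolute value less than $K$. If $\theta$ is not small, then $x\mapsto\langle x,\theta\rangle$ is injective on $\Gamma_P$ and on $\Gamma_D$. Moreover,
$$\theta\text{ and }T\theta\text{ are never both small.}\tag{3}$$
Otherwise $(x_0+qx_1)y_1-(q^2x_0+q^4x_1)y_0=0$ for two such nonzero integer vectors $x,y$. But this expression is a nonzero polynomial in $q$ whose integer coefficients have absolute value less than $q$, so it cannot vanish.

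For $1\le i\le w$, put $\theta_i=(1,i)$ and $\theta_{w+i}=T^{-1}(1,i)$. Call the indices $1,\dots,w$ *left* and the others *right*. By (3), these $k$ vectors are pairwise nonparallel.

Extend them to a set $\Theta$ containing one representative of each point of $\mathbb P^1$. Embed $\Theta\times\mathbb R^d$ in $\mathbb P^{d+1}$ by $(\theta,z)\mapsto[\theta:z]$. The graph over $\Theta$ of a linear map $\mathbb R^2\to\mathbb R^d$ is then an entire projective line. We identify the map with this line. Write
$$f_{x,x'}(\theta)=(\langle x,\theta\rangle,\langle x',T\theta\rangle).$$
By (3), for $x,x'$ in $\Gamma_P$ or in $\Gamma_D$, the value $f_{x,x'}(\theta)$ always determines at least one of $x,x'$. At a left index it determines $x'$, and at a right index it determines $x$.

**The frame.** Let $\mathcal G=\{f_{y,y'}:y,y'\in\Gamma_D\}$ and $\Omega_i=\{(\theta_i,g(\theta_i)):g\in\mathcal G\}$. Then $|\mathcal G|=MD$ with $M=w^2D^3$.

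For $1\le i\le w$, the form $y_0+iy_1$ takes at most $2wD$ values on $\Gamma_D$, each at most $D$ times. Any real line contains at most $wD$ points of $\Gamma_D$. These facts give (F1) and (F2). Choose sites as in Lemma 3, and assume its conclusions.

For a relation $R$, call $g\in\mathcal G$ *$R$-admissible* if, for every $(a,b)\in R$, it contains a left site with colour in $\Lambda_a$ or a right site with colour in $\Lambda_b$.

**Carriers.** We encode vertices by modular parabolas, as in Erdős's no-three-in-line construction:
$$C_u=\{x\in\Gamma_P:x_1\equiv x_0^2+u\pmod P\}.$$
These sets are disjoint and have size $wP$.

The integer points of a real line reduce modulo $P$ into a line of $\mathbb F_P^2$, which meets the parabola at most twice. Each residue class has $w$ points in $\Gamma_P$, all with the same $x_1$. Therefore:

$(\ast)$ Any real line contains at most $2w$ points of $C_u$. A line $x_0+ix_1=\text{const}$ contains at most two.

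A *carrier* of the constraint $(u,v,R)$ is a map $f=f_{x,x'}$ with $x\in C_v$ and $x'\in C_u$. Its value at a left index determines $u$, and its value at a right index determines $v$.

Put $J=nw^2P^2$. At each index, the carriers take at most $(nwP)(2wP)=2J$ values in total.

Now take a random constraint and a uniform carrier $f$ of it. For all $\theta\in\Theta$, all indices $i$ and all $z\in\mathbb R^2$,
$$\Pr[f(\theta)=z]\le2w/J,\qquad\Pr[f(\theta_i)=z]\le2/J.\tag{4}$$
Indeed, the event determines one of $x,x'$, which takes any given value with probability at most $1/(nwP)$. Conditioned on that value and on the constraint, the other is uniform in its parabola, and $(\ast)$ applies.

**The instance.** For every constraint $(u,v,R)$, every carrier $f$ of it, and every $R$-admissible $g$, put the line
$$\{(\theta,f(\theta),g(\theta)):\theta\in\Theta\}\subset\mathbb P^5$$
into $\mathcal L$. Set $B=8kJm\sigma/r$. Since $Z=(rs)^{O(1)}$ and $k=16rs$, the size and running time are as claimed.

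### 4.4 Completeness

Fix a labelling that satisfies all constraints. Consider an index $i$ and a value $z$ taken there by a carrier. It determines a vertex, with label $a$ say. Select all points $(\theta_i,z,h)$ such that $(\theta_i,h)$ has a colour in $\Lambda_a$.

By (A), we select at most $k\cdot2J\cdot(m/r)\cdot4\sigma=B$ points. By admissibility, they meet every line of $\mathcal L$.

### 4.5 Soundness

Suppose that $H\subseteq\Theta\times\mathbb R^4$ meets all lines of $\mathcal L$ and that
$$|H|\le rB/2^{15}=2^{-12}kJm\sigma .$$
We construct a labelling of value at least $1/(160r^2)$.

Choose a random constraint $(u,v,R)$, a uniform carrier $f=f_{x,x'}$ of it, and an independent uniform $\omega\in\mathcal G$. Put
$$X_f=\{(\theta,h):(\theta,f(\theta),h)\in H\},\qquad\Delta_i=\Delta_i(X_f\cap\Omega_i,\omega).$$
The set $X_f$ meets every $R$-admissible line. Since $H$ is fixed, $\Delta_i$ depends only on $i$, $\omega$ and $f(\theta_i)$.

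By (4), $\mathbb E|X_f|\le2^{-12}k^2m\sigma$, so $|X_f|\le Z\sigma$ with probability at least $3/4$. The conclusion of (C) therefore holds for $X_f$ and $\omega$ with probability at least $3/5$.

Call a label *left-popular* if it belongs to $\operatorname{List}(\Delta_i)$ for more than half of the left indices. Define *right-popular* in the same way.

**Claim.** When the conclusion of (C) holds, some $(a,b)\in R$ has $a$ left-popular and $b$ right-popular.

*Proof.* Choose independent uniform colours $c_1,\dots,c_k$. Set $\pi(i)=c_i$ if $c_i\notin\Delta_i$, and leave $\pi(i)$ undefined otherwise.

If $a$ is not left-popular, then $|\Lambda_a\setminus\Delta_i|\ge m/(2r)$ for at least $w/2$ left indices. So the probability that $\pi$ uses no colour of $\Lambda_a$ on the left is at most $e^{-w/(4r)}=e^{-2s}$. The same holds on the right.

Since $2^{s+1}e^{-2s}<1$, some $\pi$ has the following property: on each side, it uses a colour of $\Lambda_a$ for every label $a$ that is not popular on that side. If the claim failed, every line realizing this $\pi$ in $S$ would be $R$-admissible. By (C), one such line misses $X_f$, a contradiction. ∎

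Now also choose a uniform left index $i$ and a uniform right index $j$, independently. With probability at least $\frac35\cdot\frac14=\frac3{20}$, the set $\operatorname{List}(\Delta_i)\times\operatorname{List}(\Delta_j)$ meets $R$. By (4),
$$\mathbb E\big(|X_f\cap\Omega_i|+|X_f\cap\Omega_j|\big)\le\frac{2|H|}{wJ}\le2^{-10}m\sigma .$$
By (B) and Markov's inequality, the probability that $|\Delta_i|$ or $|\Delta_j|$ exceeds $m/16$ is at most $1/32+64/m<1/20$.

Define $L_i(f(\theta_i))=\operatorname{List}(\Delta_i)$ if $|\Delta_i|\le m/16$, and let it be empty otherwise. Define $L_j$ likewise. For fixed $\omega$ these are well-defined functions, which we extend by $\emptyset$ to values taken by no carrier. By (2), each of their values has at most $r/2$ labels. We have shown that
$$\Pr\big[\,L_i(f(\theta_i))\times L_j(f(\theta_j))\text{ meets }R\,\big]\ge1/10.\tag{5}$$

It remains to let each vertex choose a list without knowing the other endpoint. Given $i,j,\omega$ and $\xi,\xi'\in\{0,\dots,2wP-1\}$, put
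$$A_u=\bigcup_{y'\in C_u:\ \langle y',T\theta_j\rangle=\xi'}L_i\big(\xi,\langle y',T\theta_i\rangle\big),\qquad A'_v=\bigcup_{y\in C_v:\ \langle y,\theta_i\rangle=\xi}L_j\big(\langle y,\theta_j\rangle,\xi'\big).$$
By $(\ast)$, each union has at most two terms, and hence at most $r$ labels.

If we take $(\xi,\xi')=(\langle x,\theta_i\rangle,\langle x',T\theta_j\rangle)$, these sets contain the lists in (5). Conditioned on the constraint and on $i,j,\omega$, this pair takes each value with probability at most $4/(wP)^2$, again by $(\ast)$. That is 16 times the uniform probability.

So if $(\xi,\xi')$ is instead uniform and independent of everything else, $A_u\times A'_v$ meets $R$ with probability at least $1/160$. Now $i,j,\omega,\xi,\xi'$ are all independent of the constraint. Label each vertex by a uniform element of its set, or arbitrarily if the set is empty. The expected value of this labelling is at least $1/(160r^2)$. This proves Proposition 4. ∎

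## 5. Down to the plane and into a polygon

**Lemma 5.** Given a set $\mathcal L$ of $N$ rational lines in $\mathbb P^5$, we can compute in polynomial time a set $\mathcal L'$ of $N$ rational lines in $\mathbb P^2$ with $\tau(\mathcal L)/2\le\tau(\mathcal L')\le\tau(\mathcal L)$.

*Proof.* For $d=5,4,3$ in turn, project $\mathbb P^d$ from a point $c$. Choose $c$ outside every line and outside every plane spanned by two intersecting lines. For each triple of lines with no common point, also choose $c$ outside the following sets.

- A quadric containing the three lines. One exists because containment imposes nine linear conditions, and the quadratic forms have dimension at least ten.
- Every plane spanned by one of the three lines and an intersection point of the other two.

These sets lie in $O(N^3)$ computable hypersurfaces of degree at most two. A suitable $c$ can thus be found by searching an integer grid of polynomial size.

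The projected lines are distinct. Suppose that a triple with no common point becomes concurrent. Then some line through $c$ meets all three. If it meets them in three distinct points, it lies in the quadric. Otherwise it lies in one of the listed planes. Both cases contradict the choice of $c$.

So any three concurrent lines of $\mathcal L'$ come from concurrent lines of $\mathcal L$. Since two distinct lines share at most one point, the same holds for any larger concurrent set. Each point of a hitting set for $\mathcal L'$ can therefore be replaced by at most two points of $\mathbb P^5$. The other inequality follows by projecting a hitting set. ∎

To obtain a Point Line Cover instance with optimum $\tau(\mathcal L')$, dualize $\mathcal L'$ and choose an affine chart containing all the dual points.

For Point Guard we use the spike box of Brodén, Hammar and Nilsson [BHN01].

**Lemma 6.** Given a set $\mathcal L'$ of $N\ge1$ rational lines in $\mathbb P^2$, we can compute in polynomial time a simple polygon with $3N+4$ integer vertices whose minimum number of point guards is $\tau(\mathcal L')$. We can also ensure the general position assumption of [BM17]: no three vertices are collinear, and no three lines spanned by vertices meet at a non-vertex.

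*Proof.* Choose coordinates in which the lines are $y=a_j+b_jx$, with integer coefficients and distinct slopes. Let $C\ge1$ bound all $|a_j|$ and $|b_j|$. All intersection points have $|x|\le2C$.

Take the box $Q=[-3C,3C]\times[-6C^2,6C^2]$ and put $\eta=1/(200C)$. For each $j$, attach a triangle $Q_j$ to the right side of $Q$. Its apex is on line $j$ at $x=4C$. Its base is the vertical segment of half-length $\eta$ centred on line $j$ at $x=3C$. The triangles are disjoint, so the union is a simple polygon.

An optimal hitting set can be chosen within $|x|\le2C$. A point of line $j$ in this range lies strictly on the inner side of every edge of $Q\cup Q_j$, so it sees all of $Q\cup Q_j$. Thus $\tau(\mathcal L')$ guards suffice.

Conversely, a guard that sees apex $j$ lies in the cone spanned by $Q_j$ at that apex. Its vertical distance from line $j$ is at most $7\eta<\gamma:=1/(20C)$.

Suppose a guard with abscissa $x$ sees apexes $1,2,3$. Put $d_j=(a_j-a_1)+(b_j-b_1)x$, so that $|d_j|\le2\gamma$. The integer
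$$(a_2-a_1)(b_3-b_1)-(a_3-a_1)(b_2-b_1)=d_2(b_3-b_1)-d_3(b_2-b_1)$$
has absolute value at most $8C\gamma<1$. It is therefore zero, and the three lines are concurrent. Hence all lines whose apexes one guard sees have a common point, and at least $\tau(\mathcal L')$ guards are needed.

For general position, move each vertex by at most $(10C)^{-6}$. The polygon stays simple, the strict inner-side conditions persist, and inside the polygon each cone stays within vertical distance $\gamma$ of its line. So the optimum is unchanged.

General position requires $O(N^6)$ nonzero polynomials of bounded degree in the vertex coordinates not to vanish. Fix the coordinates one at a time, keeping every polynomial nonzero. Each step excludes only $O(N^6)$ values. Finally, scale to integers. ∎

## 6. Proof of Theorem 1

We use three known results. Here $\nu$ is the size of a 3SAT formula. A reduction has *soundness* $\eta$ if it maps satisfiable formulas to Label Cover instances of value 1, and unsatisfiable formulas to instances of value at most $\eta$. A *projection* instance is one whose relations are graphs of partial functions from one fixed side to the other.

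- **(L1)** The PCP theorem with parallel repetition [AS98, ALMSS98, Raz98] gives soundness $\eta$ in time $\nu^{O(\log(1/\eta))}$, with $\log|\Sigma|=O(\log(1/\eta))$.
- **(L2)** Moshkovitz and Raz [MR10] give, for $\eta=\eta(\nu)$, projection instances with soundness $\eta$, with $\nu^{1+o(1)}\operatorname{poly}(1/\eta)$ edges and $\log|\Sigma|\le\operatorname{poly}(1/\eta)$. For $\eta=(\log\nu)^{-\beta}$ and sufficiently small $\beta>0$, the reduction takes polynomial time.
- **(L3)** Dinur and Steurer [DS14] show that the $t$-fold parallel repetition of a projection instance of value at most $\eta$ has value at most $(4\eta)^{t/4}$.

Proposition 4 and Section 5 turn soundness below $1/(160r^2)$ into a gap of $r/2^{16}$ for both geometric problems. The instances have size $N\le n^{O(1)}(rs)^{O(rs)}$.

**(a)** Take $r$ to be an arbitrarily large constant and use (L1). Then $s$ is constant, so the whole reduction runs in deterministic polynomial time.

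**(b)** We may assume $\varepsilon<1$. Use (L2) with $\beta$ small enough that $\log|\Sigma|=O((\log\nu)^{\varepsilon/4})$. Then apply (L3) with the constant $t=\lceil16/\beta\rceil$. The result has polynomial size, soundness $O((\log\nu)^{-4})$, and $s=O((\log\nu)^{\varepsilon/4})$.

Take $r=\Theta((\log\nu)^{1-\varepsilon/2})$. Then $rs\log(rs)=o(\log\nu)$, so the reduction runs in randomized polynomial time and $\log N=O(\log\nu)$. For large $\nu$, the gap exceeds $(\log N)^{1-\varepsilon}$.

**(c)** Take $r=\Theta(\log\nu/\log\log\nu)$ and use (L1), so that $s=O(\log\log\nu)$. The running time and the instance size are at most some $N_0=\nu^{\Theta(\log\log\nu)}$. The gap is $\Omega(r)=\Omega(\log N_0/(\log\log N_0)^2)$. ∎

**What remains open.** Theorem 1 does not give hardness $\Omega(\log N)$, and parts (b) and (c) use randomized reductions. It does not decide whether vertex guarding has a constant-factor approximation.
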